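\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\one}{\mathbf{1}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\dtop}{d^{\mathrm{top}}}
\newcommand{\ddeep}{d^{\mathrm{deep}}}

\begin{document}
\title{Market Equilibrium with Transaction Costs\\ in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two buyers of the same good often pay different amounts for it. Chakraborty, Devanur and Karande modeled this by a linear Fisher market in which buyer $i$ pays $p_j+c_{ij}$ for a unit of good $j$. For $n$ buyers, $m$ goods and total budget $B$, they find an $\epsilon$-approximate equilibrium in $O\left(\frac1\epsilon(n+\log m)mn\log(B/\epsilon)\right)$ operations.

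We give a deterministic algorithm that needs $N^{1+o(1)}\log^5((B+2)/\epsilon)$ operations, where $N=O(mn)$ is the size of the market. The exponent of $N$ is optimal. The same method solves minimum-cost generalized flow to high accuracy in almost-linear time on all graphs.
\end{abstract}

\section{Introduction}

Two buyers of the same good often pay different amounts for it. Freight has to be paid, some trades are forbidden, and sellers charge some groups more than others. Chakraborty, Devanur and Karande \cite{CDK} captured all three effects by attaching a \emph{transaction cost} to every buyer-good pair of a Fisher market.

These costs change the computational problem. Without them, money travels from buyers to goods with no loss. Equilibria then solve a convex minimum-cost flow problem \cite{Shm}, and such problems can be solved in almost-linear time \cite{CKLPPS}. With transaction costs, part of the money disappears on the way. The underlying problem becomes a \emph{generalized} flow, in which an edge multiplies the flow that crosses it. To our knowledge, no almost-linear high-accuracy algorithm was known for such flows on sparse graphs. We give one, and apply it to the market.

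\subsection*{The Market Model}

There are $n$ buyers and $m$ divisible goods, with one unit of each good. Buyer $i$ has a budget $B_i>0$, and $B=\sum_iB_i$. A unit of good $j$ gives her utility $u_{ij}\ge0$ and costs her $p_j+c_{ij}$, where $c_{ij}\ge0$ is given. The input lists the set $E$ of pairs with $u_{ij}>0$ and $c_{ij}<\infty$, and every buyer occurs in some pair. The size of the market is $N=n+m+|E|$.

Let $\alpha_i=\max_ju_{ij}/(p_j+c_{ij})$ and $0<\epsilon\le1$. As in \cite{CDK}, non-negative prices $p$ and allocations $x$ form an \emph{$\epsilon$-approximate equilibrium} if, for all $i$ and $j$,
\begin{align}
&\textstyle\sum_j(p_j+c_{ij})x_{ij}=B_i,\label{e1}\\
&\textstyle\sum_ix_{ij}\le1,\label{e2}\\
&p_j>\epsilon\ \Rightarrow\ \textstyle\sum_ix_{ij}\ge1/(1+\epsilon),\label{e3}\\
&x_{ij}>0\ \Rightarrow\ u_{ij}\ge\alpha_i(p_j+c_{ij})/(1+\epsilon).\label{e4}
\end{align}

\noindent\textbf{Remark}: Like \cite{CDK}, we count operations on real numbers and not on bits. Our operations are arithmetic, comparisons, and evaluations of $\exp$ and $\ln$.

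\subsection*{Our Results and Methods}

We compute an $\epsilon$-approximate equilibrium deterministically in $N^{1+o(1)}\log^5((B+2)/\epsilon)$ operations. The bound holds for every $\epsilon$ and does not depend on the magnitudes of the utilities or the costs. The exponent of $N$ cannot be lowered: if an algorithm neither reads $u_{ij}$ nor outputs a positive $x_{ij}$, then a large enough $u_{ij}$ makes its answer violate \eqref{e4}.

We reduce the market to linear programs with two variables per inequality. We solve these by repeatedly moving all the variables on one side of a cut, as van den Brand et al.\ \cite{BCK} do for ordinary flows. There are three difficulties.

\vspace{1mm}
\noindent - For an ordinary flow, raising all the dual variables of a set equally disturbs only the constraints on its boundary. With gains it disturbs the inner constraints too. We therefore give each variable a positive \emph{speed}, chosen so that the inner constraints change slowly.

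\vspace{1mm}
\noindent - Good speeds depend globally on the current point, and recomputing them is too expensive. Our main idea is to make the speeds variables of the potential function. The potential is no longer convex. We show nevertheless that, away from the optimum, moving either the variables or the speeds of some set decreases it. Both kinds of move are measured by cuts in an ordinary graph.

\vspace{1mm}
\noindent - At high accuracy the capacities of this graph span too wide a range for one cut data structure. We use one structure for each window of capacities. Moves in different windows do not commute, and we give a representation of the current point that lets all of them be applied implicitly.

\subsection*{Related Work}

The algorithm of \cite{CDK} extends the auction of Garg and Kapoor \cite{GK}. The same paper gives a convex program for the equilibria, which is our starting point. Each of its terms and constraints involves at most two variables, so later work on generalized flows bears on it.

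V\'egh \cite{Vegh} gave a combinatorial algorithm for concave generalized flows, roughly quadratic in the number of edges, and applied it to markets. The closest work is that of Jiang, Li, Sidford and Zhang \cite{JLSZ}, who minimize sums of convex functions of two variables by a randomized interior point method. With $n+m$ variables and $N$ terms, their bound is $\widetilde O((n+m)\sqrt N+N)$, where $\widetilde O$ hides logarithms of the size, the magnitudes and the accuracy. This is $\widetilde O(N^{3/2})$ for sparse markets. Our bound is smaller by a polynomial factor whenever $N\le(n+m)^{2-\Omega(1)}$. When $N=\Theta((n+m)^2)$, theirs is nearly linear and has the smaller overhead.

For generalized flows with linear costs on $V$ vertices and $M$ edges, Daitch and Spielman \cite{DS} obtained $\widetilde O(M^{3/2})$. Jiang, Kapralov, Li and Sidford \cite{JKLS} obtained $\widetilde O(M+V^{3/2})$. Both papers rescale the vertices so that a graph with gains resembles an ordinary graph. Our speeds play this role, but they are maintained in a different way.

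Several of our tools are borrowed. Potential reduction in an $\ell_1$ norm, with a small power as the barrier, is due to Chen et al.\ \cite{CKLPPS}, and its version for cuts is from \cite{BCK}. Penalties of the form $\cosh$ appear in \cite{CLS}. Our reduction from convex to linear programs combines piecewise linear approximation \cite{HS} with iterative refinement \cite{AKPS}. Our cut data structure follows the design of \cite{BCK}, which builds on the expander hierarchy of \cite{GRST}. Since we need further operations, we derive it in Appendix \ref{app:ds} from a theorem of Hua, Kyng, Probst Gutenberg and Wu \cite{HKPW}. That theorem is the only result we use without proof.

\subsection*{Extensions and Open Problems}

Appendix \ref{app:flow} solves minimum-cost generalized flow in $M^{1+o(1)}\log^5T$ operations, where $T$ bounds the data and the inverse of the additive error.

The factor $N^{o(1)}$ comes from the data structure, and we do not know how to make it polylogarithmic. Our algorithm is centralized, so it does not answer the question in \cite{CDK} about fast distributed processes.\\

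\noindent\textbf{Outline}: Section \ref{sec:algo} describes the algorithm. Section \ref{sec:analysis} proves the lemmas stated there and bounds the running time.

\section{Algorithm}\label{sec:algo}

\begin{theorem}\label{thm:main}
A deterministic algorithm computes an $\epsilon$-approximate equilibrium in\\ $N^{1+o(1)}\log^5((B+2)/\epsilon)$ operations.
\end{theorem}

\subsubsection*{Overview}

Call a nonzero row vector \emph{monotone} if it has at most one positive entry and at most one negative entry. Most of our work goes into the following theorem.

\begin{theorem}\label{thm:lp}
Consider minimizing a linear function $\ell(y)$ subject to $M$ constraints $s_e(y)=s_e(0)+A_ey\ge0$, which include $-1\le y_v\le1$ for every variable $v$. Suppose each row $A_e$ is monotone and $\|A_e\|_1\le3s_e(0)$. For any $L\ge1$, a feasible point within $2^{-L}\|\ell\|_1$ of the optimal value can be found in $M^{1+o(1)}L^2$ operations.
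\end{theorem}

\begin{corollary}\label{cor:convex}
Let $F(y)=\sum_{e=1}^Mf_e(A_ey)$, where the rows are monotone and each $f_e$ is convex, with a derivative computable in $O(1)$ operations. Let a box be given. Suppose $T\ge\max(M,2)$ bounds the absolute values of the coordinates in the box, the entries of the rows, and the derivatives $f_e'(A_ey)$ on the box. Then $F$ can be minimized over the box to within $1/T$ in $M^{1+o(1)}\log^5T$ operations.
\end{corollary}

The algorithm for Theorem \ref{thm:lp} runs in \emph{rounds}. A round fixes a weight $t$ for the objective and decreases a potential by a sequence of \emph{moves}. When no useful move is left, $t$ is doubled. We describe the potential, the graph in which moves are found, and the round itself. We then obtain prices and allocations from Corollary \ref{cor:convex}.

\medskip
\textbf{Notation}: By repeating constraints, assume that $M$ exceeds a large absolute constant. Let $\gap(y)$ be $\ell(y)$ minus the optimal value. Products and quotients of vectors are taken coordinatewise, and $\cdot$ is the inner product. Put
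\[R=2\ln M,\qquad \nu=\frac1{50R},\qquad\kappa=\frac{\nu^2}{64R}.\]
A \emph{state} is a pair $(y,w)$ in which all slacks $s_e=s_e(y)$ and all speeds $w_v$ are positive. Let $\rho_e=A_ew/s_e$. The variables of a constraint $e$ are always written $a$ and $b$. If there are two, then $a$ has the positive coefficient and $k_e=A_{ea}w_a/s_e$. If there is one, then $a=b$ and $k_e=0$. In both cases, for every vector $z$,
\begin{equation}\label{eq:id}
A_e(wz)/s_e=k_e(z_a-z_b)+\rho_ez_b.
\end{equation}

\subsubsection*{The potential}

A round begins at a state $(y^0,w^0)$, whose quantities carry the superscript $0$. We call $(y^0,w^0,t)$ a \emph{good start} if:

\smallskip
S1: $t\gap(y^0)+\sum_e\cosh\rho^0_e\le4M$.

S2: Every state with $t\gap(y)\le4M$ and $\max_e|\rho_e|\le R$ has $s\le M^2s^0$ and $w\le M^4w^0$.

\smallskip
\noindent The potential of the round is
\[\Phi=t\gap(y)+\sum_e\psi_e,\qquad\psi_e=\left(\frac{s_ew_aw_b}{s^0_ew^0_aw^0_b}\right)^{-\nu}\cosh\rho_e.\]
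Let $\theta_e=\nu+\rho_e\tanh\rho_e\ge\nu$. When $y$, respectively $w$, moves in the direction $wz$, the derivative of $\Phi$ is
\[D_y(z)=t\ell(wz)-\sum_e\psi_e\theta_e\frac{A_e(wz)}{s_e},\qquad
D_w(z)=\sum_e\psi_e\left(\tanh\rho_e\frac{A_e(wz)}{s_e}-\nu z_a-\nu z_b\right).\]
Each constraint stores the values that its quantities had when it was last \emph{refreshed}. We mark these with a hat. They define the approximate gradients
\[g=t\nabla\ell-\sum_e\frac{\hat\psi_e\hat\theta_e}{\hat s_e}A_e^\top,\qquad
g'=\sum_e\hat\psi_e\left(\frac{\tanh\hat\rho_e}{\hat s_e}A_e^\top-\frac{\nu\one_a}{\hat w_a}-\frac{\nu\one_b}{\hat w_b}\right).\]
We maintain four invariants. Here $P\ge M^2$ is a suitable number of the form $2^{O(\log^2M)}$.

\smallskip
I1: $(y,w)$ is a state and $\Phi\le4M$.

I2: $|\rho_e|\le R$ and $\psi_e\ge\frac12\cosh\rho_e$.

I3: The numbers $\psi_e$ and $(1+k_e)/(1+k_e^0)$, and their product, lie in $[1/P,P]$.

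I4: $\psi_e$, $1+k_e$, $w_a$ and $w_b$ are within a factor $2$ of the values stored at $e$.

\subsubsection*{Construction and properties of the constraint graph}

The undirected multigraph $G$ has a vertex for each variable and one extra vertex $o$. A constraint $e$ contributes edges $ao$ and $bo$, each of capacity $\hat\psi_e$. If $a\ne b$, it also contributes an edge $ab$ of capacity $\hat\psi_e(1+\hat k_e)$. Define
\[|z|_e=(1+\hat k_e)|z_a-z_b|+|z_a|+|z_b|,\qquad\|z\|=\sum_e\hat\psi_e|z|_e.\]
For a set $S$ of variables, $\|\one_S\|$ equals the capacity $\cp(\partial S)$ of the edges leaving $S$.

\begin{lemma}\label{lem:stop}
Suppose I1--I4 hold, and $|D_y(\one_S)|$ and $|D_w(\one_S)|$ are at most $\kappa\cp(\partial S)$ for every set $S$ of variables. Then $(y,w,2t)$ is a good start.
\end{lemma}
\begin{proof}
Any $z$ equals $\int_0^\infty(\one_{\{z>r\}}-\one_{\{z<-r\}})\,dr$, and $\|z\|$ is the integral of the sum of the two cut capacities. So $|D_y(z)|,|D_w(z)|\le\kappa\|z\|$ for all $z$. Write $\Psi=\sum_e\psi_e\le4M$ and
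\[X=\sum_e\psi_e|A_e(wz)|/s_e,\qquad Z=\sum_e\psi_e(|z_a|+|z_b|).\]
By \eqref{eq:id}, I2 and I4,
\begin{equation}\label{eq:norms}
|A_e(wz)|/s_e\le R|z|_e,\qquad\|z\|\le4(X+2RZ).
\end{equation}
A monotone row satisfies $|A_e(w|z|)|\le|A_e(wz)|$. Hence
\begin{equation}\label{eq:speed}
D_w(|z|)\le X-\nu Z.
\end{equation}

Let $y'$ be feasible and take $z=(y'-y)/w$. The number $r_e=A_e(wz)/s_e$ is at least $-1$, so $-r_e\le2-|r_e|$. Therefore
\[D_y(z)\le t\ell(y'-y)+2\sum_e\psi_e\theta_e-\nu X.\]
Also $D_w(\one)=\sum_e\psi_e\theta_e-3\nu\Psi$. Combining these with \eqref{eq:speed}, and then using \eqref{eq:norms},
\begin{align*}
D_y(z)+\tfrac\nu2D_w(|z|)-2D_w(\one)&\le t\ell(y'-y)+6\nu\Psi-\tfrac\nu2X-\tfrac{\nu^2}2Z\\
&\le t\ell(y'-y)+6\nu\Psi-4\kappa\|z\|.
\end{align*}
Since $\||z|\|\le\|z\|$ and $\|\one\|\le4\Psi$, the left side is at least $-2\kappa\|z\|-8\kappa\Psi$. Thus
\begin{equation}\label{eq:key}
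t\gap(y)+2\kappa\|z\|\le t\gap(y')+7\nu\Psi\le t\gap(y')+M/2.
\end{equation}

\emph{S1.} An optimal $y'$ gives $2t\gap(y)\le M$. From $D_w(\one)\le4\kappa\Psi$ we get $\sum_e\psi_e\rho_e\tanh\rho_e\le3\nu\Psi$. If $|\rho_e|\ge1$, then $\cosh\rho_e\le4\psi_e\rho_e\tanh\rho_e$ by I2. Otherwise $\cosh\rho_e\le2$. So $\sum_e\cosh\rho_e\le2M+12\nu\Psi\le3M$.

\emph{S2.} Let $(y',w')$ be a state with $2t\gap(y')\le4M$ and $|A_ew'|\le Rs_e(y')$ for all $e$. By \eqref{eq:key}, $\|z\|\le2M/\kappa$. By \eqref{eq:norms}, $s_e(y')/s_e\le1+2R\|z\|\le M^2$. Now take $z=w'/w$ instead, so that $X\le4RM^3$. By \eqref{eq:norms} and \eqref{eq:speed},
\[-4\kappa(X+2RZ)\le D_w(z)\le X-\nu Z.\]
Hence $Z\le4X/\nu$, and $z_v\le2Z\le M^4$ for every $v$.
\end{proof}

So a round can end unless some set has a large derivative compared with its cut. We look for such sets with the following data structure.

\begin{lemma}\label{lem:ds}
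There is a $\gamma=M^{o(1)}$, $\gamma\ge1$, for which the following holds. Let $\delta>0$. Let $H$ be a changing graph with at most $|H|=O(M)$ vertices and edges, whose capacities lie in a fixed range of ratio $2^{O(\log^2M)}$. Each vertex $v\ne o$ is adjacent to $o$ whenever a query or move is made. It carries weights $\omega_v,\omega'_v$ and a triple $(Y_v,Y'_v,W_v)$, initially $(0,0,1)$.

One can deterministically maintain \emph{candidates} $(S,U)$, with $o\notin S$ and $U\ge\cp(\partial S)$, such that every set $S'\not\ni o$ can be written in terms of candidates as
\begin{equation}\label{eq:decomp}
\one_{S'}=\sum_r\pm\one_{S_r},\qquad\sum_rU_r\le\gamma\cp(\partial S').
\end{equation}
Initialization takes $\gamma|H|$ operations, and each of the following takes $\gamma$ amortized operations.
\begin{itemize}
\item Insert or delete an edge, change a weight, or read a triple.
\item Find a candidate maximizing $|\sum_S\omega_vW_v|/U$, or one maximizing $|\sum_S\omega'_vW_v|/U$, and return both of its sums.
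\item Make a move on a candidate $(S,U)$. This applies a given map $(Y,Y',W)\mapsto(Y+\eta_1W,Y'+\eta_2W,\eta_3W)$, $\eta_3>0$, to all triples in $S$. The \emph{length} of the move is $\delta/U$.
\end{itemize}
After each move some edges are \emph{reported}, at most two per move on average. Afterwards, for every edge $f$, the moves that cut $f$ since it was inserted or last reported have total length below $\delta/\cp(f)$.
\end{lemma}
\begin{proof} See Appendix \ref{app:ds}.\end{proof}

Set $\kappa'=\kappa/(100\gamma)$, $\delta=\kappa'/R^5$ and $Q=P^{10}$.

\medskip
\noindent\textbf{Windows}: The \emph{size} of the edge $ab$ of a constraint $e$ is $1+k_e^0$, and edges at $o$ have size $1$. Sizes are fixed during a round. By I3, each capacity is within a factor $P$ of the size. For $i\ge1$, an \emph{$i$-block} is a connected component of the variables under the edges of size at least $Q^i$. We apply Lemma \ref{lem:ds} to each of the following graphs, with loops discarded.
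\begin{itemize}
\item The \emph{top window} $G_0$ is $G$ with all $3$-blocks contracted.
\item For $1\le i\le I$ and each $1$-block $K$, the \emph{deep window} $G_{i,K}$ consists of $K$ and its edges of size at least $Q^i$, with all $(i+3)$-blocks contracted. Each of its vertices is joined to $o$ by an artificial edge of capacity $Q^{i+1}/M$.
\end{itemize}
Here $I$ is the least positive integer for which $Q^I$ exceeds all sizes.

We view candidates as sets of variables. Every candidate has $U\ge\cp(\partial S)$ in $G$ itself. This is clear for $G_0$. For $G_{i,K}$, the omitted edges that leave $S$ have total capacity at most $3MPQ^i\le Q^{i+1}/M$, which one artificial edge covers.

\medskip
\noindent\textbf{Representing the state}: Fix a variable $r_K$ in each $1$-block $K$. For a variable $v\in K$, let $Y_v,W_v$ be the entries held by its $3$-block in $G_0$, and write $Y_K,W_K$ for those of $r_K$. Let $(\xi_v,\zeta_v)$ be the sum, over $i$, of the pairs $(Y,Y')$ held by the vertex of $G_{i,K}$ containing $v$. The current state is
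\begin{equation}\label{eq:state}
y_v=y_v^0+w_v^0(Y_v+\xi_v+Y_K\zeta_v),\qquad w_v=w_v^0(W_v+W_K\zeta_v).
\end{equation}
For a set $S$ of variables, define two directions, both linear in $\one_S$:
\[\dtop_v(S)=w_v^0\bigl(\one_S(v)W_v+\one_S(r_K)W_K\zeta_v\bigr),\qquad\ddeep_v(S)=w_v^0W_K\one_S(v).\]
We will show that both are close to $w\one_S$. The direction $d$ of a candidate is $\dtop(S)$ in the top window and $\ddeep(S)$ in a deep one. By \eqref{eq:state}, the following moves on $S$ add exactly $\eta d$ to one of $y,w$ and leave the other unchanged.
\begin{center}
\begin{tabular}{|l|c|c|}\hline
&$y\leftarrow y+\eta d$&$w\leftarrow w+\eta d$\\\hline
Top window&$Y\leftarrow Y+\eta W$&$W\leftarrow(1+\eta)W$\\\hline
Deep window&$\xi\leftarrow\xi+\eta W_K$&$\zeta\leftarrow\zeta+\eta,\quad\xi\leftarrow\xi-\eta Y_K$\\\hline
\end{tabular}
\end{center}
In every window, a block $C$ has weight $\omega_C=\sum_{v\in C}g_vw_v^0$. In $G_0$, the block containing $r_K$ gets the extra weight $\sum_{v\in K}g_vw_v^0\zeta_v$. The weights $\omega'$ are defined in the same way from $g'$. The two sums returned for a candidate are then $g\cdot d$ and $g'\cdot d$ in $G_0$. In $G_{i,K}$, where the third entries of the triples stay $1$, they are these numbers divided by $W_K$.

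The two \emph{scores} of a candidate are the absolute values of its sums divided by $U$. In $G_{i,K}$ we also multiply them by $\hat w_{r_K}/w^0_{r_K}$, taken from a fixed constraint on $r_K$. The best scores of all windows are kept in a heap.

\medskip
\noindent\textbf{A Round}

\textbf{Step 1}: Refresh all constraints and initialize the windows.

\textbf{Step 2}: Find the highest score, its candidate $(S,U)$, and the corresponding direction $d$ (which stays implicit).
\begin{itemize}
\item[]\textbf{Event 2a} - The score is at most $\kappa'$: End the round. The next one starts from $(y,w,2t)$.
\item[]\textbf{Event 2b} - The score exceeds $\kappa'$ and comes from $g$: Move $y\leftarrow y+\eta d$, where $|\eta|=\delta/U$ and $\eta\,g\cdot d<0$.
\item[]\textbf{Event 2c} - The score exceeds $\kappa'$ and comes from $g'$: Move $w\leftarrow w+\eta d$, where $|\eta|=\delta/U$ and $\eta\,g'\cdot d<0$.
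\end{itemize}

\textbf{Step 3}: Refresh each constraint that owns a reported edge, deleting and reinserting its edges. Update the weights and return to Step 2.

\begin{lemma}\label{lem:move}
In a round with a good start, I1--I4 always hold, and each move decreases $\Phi$ by at least $\kappa'\delta/4$. Hence the round makes $M^{1+o(1)}$ moves.
\end{lemma}

\begin{lemma}\label{lem:end}
When such a round reaches Event 2a, the hypothesis of Lemma \ref{lem:stop} holds.
\end{lemma}

Both lemmas are proved in Section \ref{sec:analysis}.

\subsubsection*{Prices and allocations}

We return to the market. Scale each buyer's utilities so that the numbers $\bar u_{ij}=u_{ij}/(1+c_{ij})$ have maximum $1$ over $j$. This does not affect \eqref{e1}--\eqref{e4}. Put
\[\tau=\frac\epsilon{14},\quad\bar p=4(B+1),\quad B_i'=B_i+\frac{\tau\epsilon}n,\quad\sigma=\frac{\tau\epsilon^2}{2\bar p},\quad\delta_0=\frac{\tau^2\epsilon}{3\bar pn},\quad\pi_{ij}=\frac{p_j+c_{ij}}{1+c_{ij}}.\]
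We use a penalized form of the convex program of \cite{CDK}:
\[F(p,\beta)=(1-4\tau)\sum_jp_j-\sum_iB_i'\ln\beta_i+\frac1{2\sigma}\sum_{(i,j)\in E}(\bar u_{ij}\beta_i-\pi_{ij})_+^2\]
on the box $\epsilon/2\le p_j\le\bar p$, $\epsilon/4\le\beta_i\le3\bar p$. On this box $\epsilon/2\le\pi_{ij}\le\bar p$. Each partial derivative is $\Lambda$-Lipschitz in its own coordinate, where $\Lambda=N/\sigma+4\bar p/\epsilon^2$.

We minimize $F$ to within $\delta_0^2/(4\Lambda)$ by Corollary \ref{cor:convex}. We output $p$, together with the allocation $x$ given on $E$ by
\[\lambda_{ij}=\frac{(\bar u_{ij}\beta_i-\pi_{ij})_+}\sigma,\qquad\tilde x_{ij}=\frac{\lambda_{ij}}{1+c_{ij}},\qquad\mu_i=\sum_j(p_j+c_{ij})\tilde x_{ij},\qquad x_{ij}=\frac{B_i}{\mu_i}\tilde x_{ij}.\]

\begin{theorem}\label{thm:correct}
The pair $(p,x)$ is an $\epsilon$-approximate equilibrium.
\end{theorem}
\begin{proof}
If a coordinate is at least $\delta_0$ above its lower bound, its partial derivative is at most $\delta_0$. If it is at least $\delta_0$ below its upper bound, the derivative is at least $-\delta_0$. Otherwise a change of $\delta_0/\Lambda$ would decrease $F$ by $\delta_0^2/(2\Lambda)$. The derivatives are
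\[\frac{\partial F}{\partial p_j}=1-4\tau-\sum_i\tilde x_{ij},\qquad\frac{\partial F}{\partial\beta_i}=\sum_j\bar u_{ij}\lambda_{ij}-\frac{B_i'}{\beta_i}.\]

If $\beta_i\le\epsilon/2$, then all $\lambda_{ij}$ vanish and $\partial F/\partial\beta_i\le-2\tau/n<-\delta_0$, which is impossible. So $\beta_i>\epsilon/2$. Since $\beta_i\delta_0\le\tau B_i'$, it follows that $\sum_j\bar u_{ij}\beta_i\lambda_{ij}\le(1+\tau)B_i'$. Whenever $\lambda_{ij}>0$ we have $\bar u_{ij}\beta_i>\pi_{ij}\ge\epsilon/2$. Hence $\lambda_{ij}\le\bar p/\epsilon$, and so $\sigma\lambda_{ij}\le\tau\pi_{ij}$. That is,
\begin{equation}\label{eq:bpb}
\bar u_{ij}\beta_i\le(1+\tau)\pi_{ij}\quad\text{for all }(i,j)\in E.
\end{equation}
Thus $\alpha_i\le(1+\tau)/\beta_i$, while $\lambda_{ij}>0$ implies $u_{ij}/(p_j+c_{ij})>1/\beta_i$. This proves \eqref{e4}.

Taking $\bar u_{ij}=1$ in \eqref{eq:bpb} gives $\beta_i\le2\bar p$. So $\beta_i$ is far from its upper bound as well, and $\sum_j\bar u_{ij}\beta_i\lambda_{ij}\ge(1-\tau)B_i'$. As $\mu_i=\sum_j\pi_{ij}\lambda_{ij}$, we obtain
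\[\frac{1-\tau}{1+\tau}B_i'\le\mu_i\le(1+\tau)B_i'.\]
In particular $x$ is well defined, and \eqref{e1} holds by construction.

Every good has $\sum_i\tilde x_{ij}\le1-3\tau$. For $p_j\le\bar p/2$ this follows from the derivative. For larger $p_j$ it follows from $\sum_i\tilde x_{ij}\le\sum_i\mu_i/p_j\le(1+\tau)/2$. Since $(1-3\tau)(1+\tau)\le1-\tau$, we get \eqref{e2}.

Finally, let $p_j>\epsilon$. The derivative gives $\sum_i\tilde x_{ij}\ge1-5\tau$, and $\tilde x_{ij}\le\mu_i/\epsilon$ for each $i$. Hence
\[\sum_ix_{ij}=\sum_i\frac{B_i'-\tau\epsilon/n}{\mu_i}\,\tilde x_{ij}\ge\frac{1-5\tau}{1+\tau}-\tau\ge1-\frac\epsilon2\ge\frac1{1+\epsilon},\]
which is \eqref{e3}.
\end{proof}

\section{Analysis}\label{sec:analysis}

\subsection*{Correctness of the Algorithm}

We first compare the directions of our moves with $w\one_S$. If $S$ splits no $1$-block, then $\dtop(S)=w\one_S$. Call a move \emph{fine} if it is made in a deep window or if its set splits a $1$-block. A fine move has $U\ge Q/P=P^9$, and so its length is at most $P^{-9}$.

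\begin{lemma}\label{lem:dir}
Suppose at most $P$ moves have been made in the round, and I1--I4 have held so far. Then $w_v/w_v^0=(1+o(1))W_K$ for $v\in K$. Moreover, let $S$ be any set of variables, and let $z$ be $\dtop(S)/w$ or $\ddeep(S)/w$. Then for every constraint $e$,
\begin{equation}\label{eq:dir}
|z-\one_S|_e\le P^{-7}|\one_S|_e+P^4,
\end{equation}
and all entries of $z-\one_S$ are $O(P^{-8})$.
\end{lemma}
\begin{proof}
Let $\chi_v=W_v/W_K$. Only fine moves change $\chi_v$ or $\zeta_v$, so both $\chi_v-1$ and $\zeta_v$ are $O(P^{-8})$. The first claim follows from \eqref{eq:state}.

We have $z_v-\one_S(v)=\iota_v\varphi_v$, where in the top and deep cases respectively
\[\iota_v=\one_S(r_K)-\one_S(v),\ \ \varphi_v=\frac{\zeta_v}{\chi_v+\zeta_v};\qquad\qquad\iota_v=\one_S(v),\ \ \varphi_v=\frac1{\chi_v+\zeta_v}-1.\]
In both cases $\varphi_v=O(P^{-8})$. This gives \eqref{eq:dir} if $a=b$, or if $S$ separates $a$ from $b$. It also gives \eqref{eq:dir} if $a$ and $b$ lie in different $1$-blocks, since then $1+\hat k_e\le PQ=P^{11}$.

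In the remaining case $\iota_a=\iota_b$. The numbers $\ln(\chi_a/\chi_b)$ and $\zeta_a-\zeta_b$ change only in moves that cut the edge $ab$. Each such move has length at most $P/(1+k_e^0)$, so both numbers are $O(P^2/(1+k_e^0))$. Near $(\chi,\zeta)=(1,0)$ the function $\varphi$ is $O(1)$-Lipschitz. By I3, $(1+\hat k_e)|\varphi_a-\varphi_b|=O(P^3)$.
\end{proof}

We record two consequences. By I4, the scores of a candidate are within a factor $3$ of $|g\cdot d|/U$ and $|g'\cdot d|/U$. Also $\sum_e\hat\psi_e\le8M$, so \eqref{eq:dir} gives
\begin{equation}\label{eq:znorm}
\|z\|\le2\cp(\partial S)+P^5.
\end{equation}

\medskip
\noindent{\bf Proof of Lemma \ref{lem:move}:}
We first show that I2 and I3 hold along any continuous path of states that begins at $(y^0,w^0)$ and keeps $\Phi\le4M$. At the start, S1 gives $\Phi\le4M$ and $|\rho_e|<R$. As long as all $|\rho_e|\le R$, S2 shows that the first factor of $\psi_e$ is at least $M^{-10\nu}>1/2$. Then $\cosh\rho_e\le8M$, so $|\rho_e|\le\ln(16M)<R$. By continuity, I2 holds throughout. Next, each of $s_e/s_e^0$, $w_a/w_a^0$ and $w_b/w_b^0$ is at most $M^4$, and their product is at least $(4M)^{-1/\nu}$. So each lies within a factor $2^{O(\log^2M)}$ of $1$. Together with $1/2\le\psi_e\le4M$, this gives I3 and determines $P$.

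We now use induction on the moves. Each earlier move decreased $\Phi\ge0$ by $\kappa'\delta/4$. So there were at most $16M/(\kappa'\delta)=M^{1+o(1)}<P$ of them, and Lemma \ref{lem:dir} applies.

\emph{Constraints are refreshed in time.} The \emph{mileage} of $e$ is the sum of $|\eta|\,|z|_e$ over the moves since its last refresh, including the current move. Here $z=d/w$ is taken at the start of each move. We claim that the mileage is at most $31\delta$.

Let $f$ be an edge of $e$ with size in $[Q^j,Q^{j+1})$. A window of index below $j-2$ cannot cut $f$. At most three windows, of indices $j-2,j-1,j$, contain $f$. By Lemma \ref{lem:ds}, their moves that cut $f$ have total length at most $4\delta/\cp(f)$, counting the current move. A move in a window of index $i>j$ has length at most $M/Q^{i+1}$, while $\cp(f)\le PQ^i$. All such moves together add at most $MP^2/(Q\cp(f))\le\delta/\cp(f)$. We sum over the at most three edges of $e$ and use $\hat\psi_e\ge1/2$, to get $\sum|\eta|\,|\one_S|_e\le30\delta$. Only fine moves have $z\ne\one_S$, and their total length is at most $P^{-8}$. The claim now follows from \eqref{eq:dir}.

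\emph{Stored values are accurate.} Carry out each move continuously. At an intermediate point, the vector $d/w$ equals $z$ or $z/(1+\eta'z)$, where $|\eta'|\le2\delta$ and $|z_v|\le2$. Hence $|d/w|_e\le2|z|_e$. Suppose that so far $1+k_e\le2(1+\hat k_e)$ and $|\rho_e|\le2R$. By \eqref{eq:id}, per unit of mileage, $\ln w_a$ and $\ln w_b$ change by $O(1)$, $\ln s_e$ changes by $O(R)$, and $\rho_e$ changes by $O(R^2)$. Thus $\rho_e$ and the logarithms of $s_e,w_a,w_b,1+k_e,\psi_e$ stay within $O(R^2\delta)=o(1)$ of their stored values. So the supposition never fails, slacks and speeds stay positive, and I4 holds.

It follows that $\psi_e\theta_e/s_e$ and $\psi_e\tanh\rho_e/s_e$ differ from their stored values by $O(R^3\delta)\psi_e/s_e$. Likewise $\psi_e/w_a$ and $\psi_e/w_b$ have relative error $O(R^2\delta)$. By \eqref{eq:id}, for every vector $z'$,
\begin{equation}\label{eq:grad}
|D_y(z')-g\cdot(wz')|,\ \ |D_w(z')-g'\cdot(wz')|\ \le\ O(R^4\delta)\|z'\|\ =\ o(\kappa')\|z'\|.
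\end{equation}

\emph{The potential falls.} We have $\|z\|\le3U$. This is immediate if $z=\one_S$, and it follows from \eqref{eq:znorm} for a fine move. In Event 2b, $|g\cdot d|\ge\kappa'U/3$. Apply \eqref{eq:grad} with $z'=d/w$ at each point of the move, where $\|z'\|\le6U$. It shows that $\Phi$ falls at rate at least $\kappa'U/4$ throughout the move, whose length is $\delta/U$. Event 2c is the same with $g'$. This proves the decrease and I1, and hence I2 and I3.\qed

\medskip
\noindent{\bf Proof of Lemma \ref{lem:end}:}
We need a crude bound on the derivatives. If $\max_e|z|_e\le1/R$, then $y\pm wz$ are both feasible by \eqref{eq:norms}. Hence $t|\ell(wz)|\le t\gap(y)\le4M$. The other terms of $D_y$ and $D_w$ total $O(R^2M)\max_e|z|_e$. By homogeneity, for all $z$,
\begin{equation}\label{eq:crude}
|D_y(z)|,\ |D_w(z)|\ \le\ M^2\max_e|z|_e.
\end{equation}

In Event 2a, every candidate has $|g\cdot d|\le3\kappa'U$. Let $S$ be any set of variables, and let $c=\cp(\partial S)$, which is below $Q^{I+2}$.

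If $c<Q^2$, then $S$ is a union of $3$-blocks. Put $d=\dtop(S)$. By \eqref{eq:decomp} and linearity, $|g\cdot d|\le3\kappa'\gamma c$.

Otherwise $Q^{i+1}\le c<Q^{i+2}$ for some $1\le i\le I$, and $S$ is a union of $(i+3)$-blocks. The cuts of the sets $S\cap K$ in the windows $G_{i,K}$ have total capacity at most $c+Q^{i+1}\le2c$. Put $d=\ddeep(S)$. Applying \eqref{eq:decomp} in each of these windows gives $|g\cdot d|\le6\kappa'\gamma c$.

In both cases let $z=d/w$. Either $z=\one_S$ or $c\ge P^9$, so $\|z\|\le3c$ by \eqref{eq:znorm}. If $z\ne\one_S$, then \eqref{eq:dir} and \eqref{eq:crude} give $|D_y(z-\one_S)|\le M^2(2P^{-7}c+P^4)\le c/P$. By \eqref{eq:grad},
\[|D_y(\one_S)|\le6\kappa'\gamma c+o(\kappa')c+c/P\le\kappa c.\]
The same argument with $g'$ bounds $D_w(\one_S)$.\qed

\subsection*{Running Time of the Algorithm}

\noindent{\bf Proof of Theorem \ref{thm:lp}:}

\textbf{Initialization}: Assume $\ell\ne0$. Take $y^0=0$, $w^0=\one/3$ and $t=1/\|\ell\|_1$. Then $|\rho_e^0|\le1$ and $t\gap(0)\le1$, which gives S1. Every feasible point has $s\le4s^0$, and $|\rho_e|\le R$ for a bound on $y_v$ forces $w_v\le2R$. This gives S2.

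\textbf{The number of rounds}: By Lemmas \ref{lem:stop}, \ref{lem:move} and \ref{lem:end}, every round has a good start. After $\lceil L+\log_2(4M)\rceil$ rounds, S1 gives $\gap(y)\le2^{-L}\|\ell\|_1$.

\textbf{Constructing the windows}: Sizes are at most $2$ in the first round. By I3 they grow by a factor of at most $P$ per round, so $I=O(L+\log M)$. The windows of any one index have $O(M)$ vertices and edges in total. Step 1 therefore takes $M^{1+o(1)}L$ operations.

\textbf{Moves and refreshes}: A round has $M^{1+o(1)}$ moves, and at most twice as many refreshes in Step 3. A move needs $O(1)$ calls to Lemma \ref{lem:ds}. In particular, when a deep move changes $\zeta$, the two extra weights at $r_K$ change by $\eta$ times the sums returned for the candidate. A refresh evaluates \eqref{eq:state} at two variables and changes $g,g'$ only there, which needs $O(I)$ calls. So a round takes $M^{1+o(1)}L$ operations, and the theorem follows.\qed

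\medskip
\noindent{\bf Proof of Corollary \ref{cor:convex}:}
Extend each $f_e$ linearly beyond the range of $A_ey$ on the box, so that $|f'_e|\le T$ everywhere. Let $\epsilon_0=T^{-4}/8$. Take breakpoints $0,\pm\epsilon_0,\pm2\epsilon_0,\pm4\epsilon_0,\dots$ until they pass $4T^2$. Let $[r]$ denote $r$ rounded away from zero to a breakpoint. At the current point $y$, define the convex piecewise linear functions
\[\bar f_e(s)=\int_0^sf_e'(A_ey+[r])\,dr.\]
We have $|r|\le|[r]|$ always, and $|[r]|\le2|r|$ when $|r|\ge\epsilon_0/2$. Since $f'_e$ is non-decreasing,
\[\bar f_e(s)\ge f_e(A_ey+s)-f_e(A_ey),\qquad\bar f_e(s/2)\le\tfrac12\bigl(f_e(A_ey+s)-f_e(A_ey)\bigr)+T\epsilon_0.\]
Let $y'$ minimize $\sum_e\bar f_e(A_e(y'-y))$ over the box to within $\epsilon_0$. Comparing it with the midpoint of $y$ and a minimizer of $F$ gives
\[F(y')-\min F\le\tfrac12(F(y)-\min F)+(MT+1)\epsilon_0.\]
The initial error is at most $4MT^3$, so $O(\log T)$ repetitions suffice.

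To find $y'$, translate and rescale the box so that every variable ranges over $[-1,1]$. The function to be minimized is an affine function plus $O(M\log T)$ terms $\max(\lambda y_a-c,\mu y_b)$ with $\lambda,\mu\ge0$. If $|c|\ge\lambda+\mu$, the term is affine on the box. Otherwise we replace it by $(\lambda+\mu)(3+5y_v)$, for a new variable $y_v\in[-1,1]$. We require this expression to be at least each of the two arguments of the maximum. Its range contains every value of the maximum, so the optimum is unchanged. Both new rows are monotone, with $\|A_e\|_1\le6(\lambda+\mu)$ and $s_e(0)\ge2(\lambda+\mu)$.

The objective has $\|\ell\|_1\le T^{O(1)}$, so Theorem \ref{thm:lp} applies with $L=O(\log T)$. The total cost is $(M\log T)^{1+o(1)}\log^3T\le M^{1+o(1)}\log^5T$.\qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm:main}:}
The function $F(p,\beta)$ has $N$ terms. Their rows are monotone, with entries of absolute value at most $1$. The box, the derivatives and the inverse of the accuracy are bounded by $T=(N(B+2)/\epsilon)^{O(1)}$. Corollary \ref{cor:convex} gives the stated cost, since powers of $\log N$ are absorbed in $N^{o(1)}$. Computing $x$ takes $O(N)$ more operations, and Theorem \ref{thm:correct} gives correctness.\qed

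\appendix

\section{Maintaining the candidate cuts}\label{app:ds}

We prove Lemma \ref{lem:ds}. As in \cite{BCK}, we first maintain an expander hierarchy under deletions, and then handle insertions by periodic rebuilding. Apart from the symbols of the lemma, the notation here is local.

An unweighted multigraph with loops is a \emph{$\phi$-expander} if every cut has at least $\phi$ times as many edges as the smaller of the volumes (degree sums) of its sides. A \emph{vertex split} undoes a contraction: it replaces a vertex by two and divides the ends of its edges and loops between them.

\begin{theorem}[{\cite[Theorem 1.4 and the derandomization stated after it]{HKPW}}]\label{thm:hkpw}
Let $0<\phi<1$. Let an undirected multigraph with $\mu$ edges undergo $O(\mu)$ edge deletions, vertex splits and loop insertions. For some $\gamma_0=\mu^{o(1)}$, a deterministic algorithm maintains a partition of the vertices in total time $\gamma_0\mu/\phi^2$, with these properties. The partition is only ever refined. Each part induces a $(\phi/\gamma_0)$-expander. At most $\gamma_0\phi\mu$ edges ever join different parts.
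\end{theorem}

Fix one value $\gamma_0=M^{o(1)}$, at least $\log M$, that is valid for all $\mu\le M^2$. Put $\gamma_1=8\gamma_0^2$ and $K=\lceil\exp\sqrt{\ln M\ln\gamma_1}\,\rceil=M^{o(1)}$.

\subsection*{Deletions}

\begin{lemma}\label{lem:hier}
Let a graph with $m\le M^{1+o(1)}$ vertices and edges, and capacity ratio $2^{O(\log^2M)}$, undergo edge deletions. In total time $mM^{o(1)}$ one can maintain nested partitions $\mathcal P_0,\dots,\mathcal P_h$ of its vertices into named \emph{clusters}, with $h=O(\log^2M)$, and the list $\partial C$ of edges leaving each cluster $C$, so that:
\begin{enumerate}
\item $\mathcal P_0$ consists of singletons, and no edge leaves a cluster of $\mathcal P_h$.
\item Clusters change only by splitting. A deletion changes only clusters, and lists of clusters, that contained an end of the deleted edge. For each $i$, the name of a vertex's cluster in $\mathcal P_i$ changes at most $\log_2m$ times.
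\item For every vertex set $X$, the clusters have labels in $\{0,1\}$, with $\{v\}$ labeled $\one_X(v)$, such that the clusters labeled differently from their parents have $\sum\cp(\partial C)\le q\cp(\partial X)$. Here $q=M^{o(1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\lambda_0$ be the largest capacity and $\lambda_i=\lambda_0/K^i$. Let $F_i$ be the set of edges that have at some time joined different clusters of $\mathcal P_i$. We will ensure that
\begin{equation}\label{eq:decay}
\cp(F_i)\le2Km\lambda_i.
\end{equation}
This holds for $i=0$, and it forces $F_h=\emptyset$ for some $h=O(\log^2M)$.

\emph{Construction.} The multigraph $\Gamma_i$ has the clusters of $\mathcal P_i$ as its vertices. It contains $\lfloor\cp(f)/\lambda_i\rfloor$ copies of each surviving edge $f\in F_i$. Each original vertex also owns some loops, which sit at its cluster. It owns $K$ loops for itself and $K$ for each edge initially incident to it. When an edge $f$ enters $F_{i+1}$, each of its ends receives $K\lfloor\cp(f)/\lambda_i\rfloor$ more. When a cluster of $\mathcal P_i$ splits, we insert the copies of the new edges of $F_i$ as loops, and then split the vertex of $\Gamma_i$.

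We run Theorem \ref{thm:hkpw} on $\Gamma_i$ with $\phi=1/(8K\gamma_0)$, and keep $\mathcal P_{i+1}$ as a coarsening of its partition. To \emph{repair} a cluster, we replace it by the parts inside it and add the loops that this calls for. We repeat this on the pieces until nothing changes. Initially we repair the whole vertex set. After an edge $ab$ is deleted, for $i=0,1,\dots$ in turn, we update $\Gamma_i$ and repair the cluster of $\mathcal P_{i+1}$ containing $a$. The subgraphs induced by the other clusters do not change. So every cluster of $\mathcal P_{i+1}$ induces a $1/(K\gamma_1)$-expander in $\Gamma_i$.

Assume \eqref{eq:decay} for $i$. Then $\Gamma_i$ ever contains at most $2Km$ copies, and it starts with between $Km$ and $4Km$ edges. As long as at most $m/2$ copies have been cut, it has received $O(Km)$ updates. Theorem \ref{thm:hkpw} then bounds the number of cut copies by $4Km\gamma_0\phi=m/2$, so this bound is never exceeded. The edges of $F_{i+1}$ that have copies thus have total capacity at most $m\lambda_i$. So do the edges without copies. This proves \eqref{eq:decay} for $i+1$.

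When a cluster splits, the piece with the most original vertices keeps the name. We touch only the vertices of the other pieces, with their edges, copies and loops. This gives item 2 and the running time.

\emph{Labels.} Give $D\in\mathcal P_{i+1}$ the label whose children have the larger volume in $\Gamma_i[D]$. Call the other children \emph{flipped}. Let $b_i$ be the capacity of the cut defined by the labels of $\mathcal P_i$. By expansion, the flipped clusters of $\mathcal P_i$ have total volume at most $K\gamma_1b_i/\lambda_i$. An edge $f$ leaving a child of $D$ contributes at least $\cp(f)/\lambda_i$ to that child's volume. It contributes at least $K\cp(f)/\lambda_i$ if it also leaves $D$. Hence the flipped clusters have $\sum\cp(\partial C)\le K\gamma_1b_i$, and $b_{i+1}\le(1+\gamma_1)b_i$.

If $b_i<\lambda_i$, no copy crosses the cut and nothing is flipped. So nothing happens before the first index $i_0$ with $\lambda_{i_0}\le b_0$. By \eqref{eq:decay},
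\[b_{i_0+r}\le b_0\min\{(1+\gamma_1)^r,\ 2mK^{1-r}\}.\]
Summing over $r$ gives item 3, with $q=O\bigl(K\gamma_1(1+\gamma_1)^{2+\log_K2m}\bigr)=M^{o(1)}$.
\end{proof}

\subsection*{Insertions}

Assume $q\ge\log M$ and let $d=\lceil\sqrt{\ln M/\ln q}\,\rceil$. Put $k=(2|H|)^{1/d}$ and $m_j=|H|/k^j$. Then $k$, $q^d$ and $(\log M)^{O(d)}$ are all $M^{o(1)}$.

We keep graphs $H_0=H,H_1,\dots,H_d$. To \emph{rebuild} level $j$, we start Lemma \ref{lem:hier} afresh on $H_j$ and reset all deeper levels to empty graphs. The edges present at that time are \emph{old}, and only they are passed to Lemma \ref{lem:hier}. Edges inserted later are \emph{new}, and their ends are \emph{terminals} until the next rebuild. A vertex inserted later is a singleton cluster with no parent. A cluster is \emph{marked} if it contains a terminal.

The graph $H_{j+1}$ has a vertex for each cluster name of level $j$ that has been marked. It has two kinds of edges.
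\begin{itemize}
\item Each new edge $ab$ of $H_j$ is also an edge of $H_{j+1}$, between $\{a\}$ and $\{b\}$.
\item Each marked cluster $C$ with $\partial C\ne\emptyset$ has a \emph{tree edge} to its parent, of capacity $\cp(\partial C)$.
\end{itemize}
A tree edge is deleted before its ends or the list $\partial C$ change. Its replacement is inserted once the update of $H_j$ is complete. When an update would be number $\lfloor m_{j+1}\rfloor+1$ since the last rebuild of level $j$, we apply it to $H_j$ and rebuild that level. Since $m_d<1$, the graph $H_d$ is always empty.

By item 2, $r$ updates after a rebuild of $H_j$ cause $O(rh\log M)$ updates of $H_{j+1}$. Indeed, there are at most $2r$ terminals, each renamed $O(h\log M)$ times, and a deletion changes $O(h)$ existing lists. So $H_j$ has size $O(m_jh\log M)$, and its capacity ratio remains $2^{O(\log^2M)}$. Each update of $H$ causes $(\log M)^{O(d)}$ amortized updates over all levels. A rebuild of level $j$ costs $m_jM^{o(1)}$, including all later work of Lemma \ref{lem:hier}. It is paid for by the more than $m_j/k$ updates that triggered it. The amortized cost is therefore $M^{o(1)}$.

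\medskip
\noindent\textbf{Candidates}: Join all levels into one forest. An unmarked cluster keeps its parent. A marked cluster $C$ becomes a child of the singleton $\{C\}$ of the next level. The depth is $O(dh)$. For $X\subseteq V(H_j)$, let $X^\downarrow$ be the set of vertices of $H$ below the singletons of $X$. Each unmarked cluster $C$ gives a candidate with $U=\cp(\partial C)$. Its set is $C^\downarrow$, or the complement of $C^\downarrow$ if $o\in C^\downarrow$.

For $v\in V(H_j)$, let $\pi(v)$ be the lowest marked cluster containing $v$, if there is one. Let $X\subseteq V(H_{j+1})$, and let $f=ab$ be an edge of $H_j$ leaving $\pi^{-1}(X)$. If $f$ is new, it leaves $X$. If $f$ is old, its ends lie in one cluster of $\mathcal P_h$, so both $\pi(a)$ and $\pi(b)$ exist. The path between them in the hierarchy crosses the boundary of $X$ between some marked cluster $C$ and its parent. This $C$ contains exactly one of $a,b$, so $f\in\partial C$. Induction on the level gives the following.

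\begin{quote}
$(*)$ For an unmarked cluster $C$, each edge of $H$ leaving $C^\downarrow$ is obtained from $\partial C$ by repeatedly replacing a tree edge with the list of its cluster.
\end{quote}

These replacements preserve total capacity, so $U\ge\cp(\partial S)$. In particular, candidates with $U=0$ are empty and can be ignored.

For \eqref{eq:decomp}, let $X\subseteq V(H_j)$ and take the labels of item 3. Let $X'$ be the set of marked clusters labeled $1$. Telescope the labels from each $\{v\}$ up to $\pi(v)$, or to the top if $\pi(v)$ does not exist, giving a missing parent the label $0$. This writes $\one_{X^\downarrow}-\one_{X'^\downarrow}$ as a signed sum of $\one_{C^\downarrow}$, over the unmarked clusters labeled differently from their parents. By item 3, the values $U$ of these clusters and $\cp(\partial X')$ total at most $q\cp(\partial X)$. Recursing on $X'$ gives a decomposition of total cost at most $q^d\cp(\partial S')$ for $X=S'$. Since $o\notin S'$, the signs of the sets containing $o$ sum to zero. We may therefore replace those sets by their complements and reverse their signs.

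\subsection*{Moves and reports}

\noindent\textbf{Triples}: Add a common root to the forest. The allowed maps form a group, and each multiplies $W$ by a positive number. Every node stores one such map. The triple of a vertex is the image of $(0,0,1)$ under the maps on its path to the root. To apply a map to a subtree, or to give a subtree a new parent without changing its triples, it suffices to recompute the map at its top from the root paths.

Every node also stores its sums $\sum\omega_vW_v$ and $\sum\omega'_vW_v$, and heaps holding the best ratio in each child's subtree. These are computed without the maps of its proper ancestors, which scale all of them equally. So each change to the forest, to a weight or to a map affects $O(1)$ root paths, and costs $O(dh\log M)$. The ancestors of $o$ are not entered as candidates in the heaps, and we examine their complements directly at each query. A move on a complement applies the map at the root and its inverse at the cluster.

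\medskip
\noindent\textbf{Reports}: Each pair $(C,f)$ with $f\in\partial C$ has a \emph{pending amount}, initially zero. It is stored as the difference between a clock of $C$ and a stamp of the pair. Each edge of $H$ has a counter. A move on the candidate of $C$ advances the clock of $C$ by its length. To \emph{forward} $(C,f)$, we set its pending amount to zero and pass that amount on. It goes to the clock of $C'$ if $f$ is the tree edge of $C'$, and otherwise to the counter of $f$.

A \emph{chain} is a sequence of pairs in which the edge of each pair is the tree edge of the next pair's cluster. Along a chain the levels decrease and the capacities do not increase. An edge is old at only one level, so it lies in at most $2h+2$ lists. Hence at most $J=(2h+2)^{d+1}=M^{o(1)}$ chains end at any edge.

Before a pair is removed, we forward all pairs from which a chain leads to it, deepest level first, and then the pair itself. This needs at most $J$ forwardings. When levels are reset, we remove their pairs deepest level first. After each move, we forward pairs $(C,f)$ as long as one has a pending amount of at least $\delta/(2J\cp(f))$. A heap at each cluster finds these pairs. We then report every edge $f$ of $H$ whose counter is at least $\delta/(2\cp(f))$, and reset that counter.

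For an edge $f$ of $H$, add to its counter the pending amounts at the starts of all chains ending at $f$. By $(*)$, a move that cuts $f$ raises this sum by at least its length. Forwarding preserves the sum, and a chain disappears only when its contribution is zero. If $f$ is not reported, the sum is below $\delta/(2\cp(f))+J\delta/(2J\cp(f))$. This is the required guarantee.

Finally, weigh each pending amount and each counter by the capacity of its edge. A move adds weight $\delta$. Forwarding conserves weight, and carries it to a smaller level or to a counter. So, on average, a move triggers at most $2Jd$ forwardings and two reports. This completes the proof of Lemma \ref{lem:ds}.\qed

\section{Minimum-cost generalized flow}\label{app:flow}

In a generalized flow problem, an edge $e$ from $a$ to $b$ has a row $A_e$ with $-1$ at $a$ and a positive gain at $b$. The task is to minimize $c\cdot x$ subject to $A^\top x=d$ and $0\le x\le u$. We measure the error additively, as in \cite{JKLS}.

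\begin{theorem}
Consider a feasible instance with $M$ vertices and edges, whose data are at most $T\ge\max(M,2)$ in absolute value. In $M^{1+o(1)}\log^5T$ operations one can deterministically find $0\le x\le u$ with $\|A^\top x-d\|_2\le1/T$ and cost at most the optimum plus $1/T$.
\end{theorem}
\begin{proof}
Let $x^*$ be optimal, let $\sigma=T^{-6}/100$, and define
\[f_e(s)=\max_{0\le r\le u_e}\Bigl((s-c_e)r-\frac\sigma2r^2\Bigr),\qquad F(y)=\sum_ef_e(A_ey)-d\cdot y+\frac\sigma2\|y\|_2^2.\]
The maximizer $x_e=f_e'(A_ey)$ is $(A_ey-c_e)/\sigma$ truncated to $[0,u_e]$. The gradient $\nabla F=A^\top x-d+\sigma y$ is $T^{O(1)}$-Lipschitz.

Substituting $x^*$ in the maxima gives $F(y)\ge\frac\sigma2\|y\|_2^2-2T^3$, while $F(0)\le T^3$. So every $y$ with $F(y)\le F(0)+1$ has $\sigma\|y\|_2^2\le8T^3$. In particular, the global minimizer lies in a box of radius $T^{O(1)}$. Corollary \ref{cor:convex}, applied with accuracy $T^{-O(1)}$, therefore finds such a $y$ with $\|\nabla F(y)\|_2\le\sigma$. We output the corresponding $x$. It satisfies $\|A^\top x-d\|_2\le\sigma+\sqrt{8\sigma T^3}\le1/T$.

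Comparing $x$ with $x^*$ in the maxima, and using $y\cdot(A^\top x-d)\le y\cdot\nabla F(y)$, gives
\[c\cdot x-c\cdot x^*\le y\cdot(A^\top x-d)+\frac\sigma2\|x^*\|_2^2\le\sqrt{8\sigma T^3}+\sigma T^3\le\frac1T.\qedhere\]
\end{proof}

\end{document}
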